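# The Jensen–Varadhan large deviation principle for driven stochastic porous media equations and asymmetric exclusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full large deviation principle for one-dimensional conservative stochastic porous media equations with convection, when noise and diffusion vanish together. The flux may be non-convex and the diffusion degenerate. The rate function is the positive part of the entropy production. This supplies the lower bound left open by Mariani, and proves on the torus the Γ-convergence conjectured by Bellettini, Bertini, Mariani and Novaga. The same method proves the Jensen–Varadhan large deviation principle for the asymmetric simple exclusion process on a ring, for every asymmetry and without exact formulas.

## 1. Introduction

### 1.1 The problem and previous results

Motivated by statistical mechanics, Zhang [Z] proved a Freidlin–Wentzell principle for kinetic solutions of stochastic porous media equations. Fehrman and Gess [FG] treated the conservative noise that models particle systems. In both works the diffusion is fixed, and the rate function comes from a well-posed controlled equation.

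For a driven system on the Euler scale, the diffusion vanishes with the noise. The deviations are then non-entropic weak solutions of $u_t+f(u)_x=0$. Jensen [J] and Varadhan [V] proposed that their cost is the positive part of the entropy production. Kipnis and Landim [KL, Ch. 8] call large deviations of asymmetric processes "one of the main open questions in the theory of hydrodynamical limits". The obstacle is the lower bound. In Varadhan's words, "one does not see at the moment how to produce a 'general' non-entropic solution, partly because one does not know what it is."

To my knowledge, the best previous results are as follows.

- **Stochastic PDE.** For nondegenerate diffusion, Mariani [M] proved the upper bound. He proved the lower bound at "entropy-splittable" solutions, whose positive and negative entropy productions have essentially disjoint supports. The variational problem has the same gap [BBMN].
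- **Totally asymmetric exclusion (TASEP).** The upper bound, and the lower bound at special solutions, are in [J, V, Vi]. Quastel and Tsai [QT] proved a full principle on the line using determinantal formulas. Their rate function is the relaxation of the Jensen–Varadhan functional from a class of elementary solutions.
- **Partially asymmetric exclusion (ASEP).** Das and Zhu [DZ] found the one-point upper tail for step initial data.
- **Structure of solutions.** Solutions with finite entropy production have a rectifiable jump set [DOW1]. In one dimension the production is concentrated on a rectifiable set [Ma, AMT]. These results do not construct recovery sequences, and we do not use them.

### 1.2 Results

Let $\mathbb T=\mathbb R/\mathbb Z$. We assume throughout:

- $f:[0,1]\to\mathbb R$ is $L$-Lipschitz, with $L\ge1$, and is affine on no interval;
- $D$ and $a$ are continuous on $[0,1]$ and positive on $(0,1)$, with $a(0)=a(1)=0$.

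Put $A'=D$ and $\sigma=a^2$. The porous medium nonlinearity $A(u)=u^m$ is allowed for every $m\geq1$.

We work with heights $h$, the density being $u=h_x$. Fix any $h_0$ whose derivative is 1-periodic with values in $[0,1]$. Let $\mathcal X$ be the set of continuous $h$ on $[0,T]\times\mathbb R$ with $h(0)=h_0$, $h-h_0$ periodic and $0\le h_x\le1$. It is complete for the metric
$$\|h-h'\|_\infty+\|h_x-h'_x\|_{L^1([0,T]\times\mathbb T)}.$$

For a distribution $\rho$ on $(0,T)\times\mathbb T$, put
$$\|\rho^+\|=\sup\{\rho(\varphi):\varphi\in C_c^\infty,\ 0\le\varphi\le1\}.$$
If this is finite, then $\rho$ is a Radon measure and $\|\rho^+\|$ is the mass of its positive part. If $h_t+f(h_x)=0$ in distributions, set
$$\rho_v=\tfrac12\Big(\partial_t|u-v|+\partial_x\big[\operatorname{sgn}(u-v)(f(u)-f(v))\big]\Big),\qquad H(h)=\int_0^1\frac{D(v)}{\sigma(v)}\|\rho_v^+\|\,dv .$$
Otherwise set $H(h)=\infty$. This is the functional of [BBMN, M].

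**The stochastic equation.** Let $B$ be a cylindrical Brownian motion on $L^2(\mathbb T)$, and let $j=j_\varepsilon\in H^1(\mathbb T)$ be a probability density. We study
$$du+f(u)_x\,dt=\varepsilon A_\varepsilon(u)_{xx}\,dt+\sqrt{2\kappa}\,\big(a(u)\,j*dB\big)_x$$
through its height $w$:
$$dw=\big[-f(u)+\varepsilon A_\varepsilon(u)_x\big]dt+\sqrt{2\kappa}\,a(u)\,j*dB,\qquad u=w_x. \tag{1.1}$$
Here $a\in C^1[0,1]$, and $D_\varepsilon=A_\varepsilon'$ is continuous, positive on $(0,1)$, and tends to $D$ uniformly. The Itô equation has $D_\varepsilon=D$. The Stratonovich equation has $D_\varepsilon=D+\varepsilon^{-1}\kappa\|j\|_2^2(a')^2$. As $\varepsilon\to0$, we require of $j$ and $\kappa=\kappa_\varepsilon>0$ that
$$\int_{-1/2}^{1/2}|y|\,j(y)\,dy=o(\varepsilon),\qquad \kappa\|j\|_2^2=o(\varepsilon),\qquad \kappa\|j'\|_2^2\to0. \tag{1.2}$$
For a standard mollifier of width $l$, this means $l\ll\varepsilon$ and $\kappa\ll l^3$.

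A *solution* is an adapted process with paths in $\mathcal X$ that satisfies (1.1), with $A_\varepsilon(u),a(u)\in L^2(0,T;H^1)$ almost surely. Uniqueness is not needed. Solutions exist in the Itô case for small $\varepsilon$ when $D$ is Lipschitz and uniformly positive and $a\in C^2$ [M]. They exist in the Stratonovich case when $A=u^m$, $m>1$, the functions $f,a,j$ are smooth, and $(a')^2\le CD$ [DG].

**Theorem 1.** Under (1.2), every family of solutions of (1.1) satisfies the large deviation principle in $\mathcal X$, with speed $N=\varepsilon/\kappa$ and good rate function $H$.

**The control problem.** For $w\in\mathcal X$, let $H_\varepsilon(w)$ be the infimum of $\frac1{4\varepsilon}\|\psi\|_{L^2}^2$ over all $\psi$ such that
$$w_t+f(w_x)=\varepsilon A(w_x)_x+a(w_x)\psi,\qquad A(w_x)\in L^2(0,T;H^1). \tag{1.3}$$

**Theorem 2.** As $\varepsilon\to0$, sequences with bounded $H_\varepsilon$ are precompact in $\mathcal X$, and $H_\varepsilon$ Γ-converges to $H$.

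**Exclusion.** Fix $\alpha\ge0$. Particles on $\mathbb Z/N\mathbb Z$ jump to the right at rate $(1+\alpha)N$ and to the left at rate $\alpha N$, subject to exclusion. The slope of the height $h^N$ on $(\frac{i-1}N,\frac iN)$ is the occupation of site $i$. A jump from $i$ to $i+1$ lowers $h^N(i/N)$ by $1/N$, and the reverse jump raises it by $1/N$.

Let $f(v)=v(1-v)$, $\mathsf s(v)=v\log v+(1-v)\log(1-v)$ and $\mathsf q'=\mathsf s'f'$. The Jensen–Varadhan functional is
$$I_{JV}(h)=\big\|\big(\mathsf s(u)_t+\mathsf q(u)_x\big)^+\big\|$$
if $h\in\mathcal X$ solves $h_t+f(h_x)=0$, and $I_{JV}(h)=\infty$ otherwise.

**Theorem 3.** Suppose the deterministic initial heights $h^N(0)$ converge to $h_0$ uniformly on $[0,1]$. Then $h^N$ satisfies the large deviation principle for uniform convergence on $[0,T]\times[0,1]$, with speed $N$ and good rate function $I_{JV}$. Moreover, $I_{JV}=H$ for $f=\sigma=v(1-v)$ and $D=1$.

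The corresponding principles for densities follow by contraction.

**Method.** We measure the failure of the entropy condition by the defect of $h$ as a viscosity solution. At almost every time, only finitely many jumps have defect above $\delta$. We pay for these with time-reversed travelling waves, as in [BBMN]. A comparison principle shows that ignoring all the others changes the height by $O(\delta)$, however densely they lie.

## 2. Paths of finite cost

A *path* is a Lipschitz function $h(t,x)$ with $0\le h_x\le1$ and $h(t,x+1)-h(t,x)$ constant. Points are counted modulo 1 in $x$ and are taken at interior times.

A *subgradient* at $z$ is a vector $p=(p_1,p_2)$ with $h(z+\zeta)\ge h(z)+p\cdot\zeta-o(|\zeta|)$. Supergradients are defined symmetrically. The *defect* at $z$ is the supremum of $0$, of $-p_1-f(p_2)$ over subgradients, and of $p_1+f(p_2)$ over supergradients. It is bounded by a constant depending on $h$. A point is *bad* if its defect is positive. It is a *corner* if it has two subgradients, or two supergradients, with different $p_2$.

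For $u^-\ne u^+$, let $\ell$ be the affine function that agrees with $f$ at $u^\pm$. A *wedge* $W$ is a continuous function with gradient $(-f(u^-),u^-)$ to the left of a line of speed $\ell'$ and gradient $(-f(u^+),u^+)$ to its right. This line is its *axis*. Put $\iota=\operatorname{sgn}(u^+-u^-)$. Let $r=\iota(\ell-f)$ between $u^-$ and $u^+$, and $r=0$ elsewhere. For a wedge, $\rho_v$ is the measure $r(v)\,dt$ on the axis, so its cost per unit time is
$$\mathcal C(W)=\int_0^1\frac D\sigma\, r^+\,dv .$$

A point $z$ is a *jump* of $h$ if $h(z+\zeta)=W_z(z+\zeta)+o(|\zeta|)$ for a wedge $W_z$ with axis through $z$. The sub- or supergradients there are the vectors $(-\ell(v),v)$ with $v$ between $u^-$ and $u^+$. So a jump is a corner, with defect $\max r$.

We call $h$ *regular* if, for almost every $t$, there are countably many bad points at time $t$, and every bad corner at time $t$ is a jump. Define
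$$J(h)=\int_0^T\sum_{x:\,(t,x)\text{ a jump}}\mathcal C(W_{(t,x)})\,dt .$$
The integrand is measurable by the following classical fact.

**Lemma 2.1.** The corners lie on countably many Lipschitz graphs $x=\gamma_k(t)$.

*Proof.* Take $p,p'\in\mathbb Q^2$ with $p_2'-p_2=4\eta>0$, and $n\in\mathbb N$. Let $E$ be the set of $z$ such that
$$h(z+\zeta)-h(z)\ge\max(p\cdot\zeta,\,p'\cdot\zeta)-\eta|\zeta|\qquad\text{for }|\zeta|\le1/n .$$
Suppose $z,z+\zeta\in E$ and $|\zeta|\le1/n$. Adding the inequalities at the two points gives $|(p'-p)\cdot\zeta|\le2\eta|\zeta|$, hence $|\zeta_2|\le C|\zeta_1|$. These sets and their analogues for supergradients cover the corners. ∎

We will use a counting principle several times. Let $\nu$ be a finite measure on $[0,T]\times\mathbb T$, and let $\dot\nu$ be the density of the absolutely continuous part of its time marginal. For almost every $t$,
$$\sum_x\liminf_{\tau\to0}\frac1\tau\,\nu\big([t-\tau,t]\times[x-\sqrt\tau,x+\sqrt\tau]\big)\le\dot\nu(t), \tag{2.1}$$
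because the rectangles at finitely many distinct points are eventually disjoint.

### 2.1 A quantitative maximum principle

Put $g_v=h-vx+f(v)t$. Given $K\ge1$ and $z=(t,x)$, define the box
$$Q(z,\tau)=[t-\tau,t]\times[x-K\tau,x+K\tau].$$
Its *base* is its slice at time $t-\tau$. Set
$$X_v(z,\tau)=\tau^{-1}\operatorname{dist}\big(g_v(z),\,g_v(\text{base})\big).$$
Directly from the definitions:

> (∗) If the defect at $z$ exceeds $\delta\geq 0$, then for some $v$ we have $X_v(z,\tau)>\delta$ for all small $\tau$.

We call $h$ *tame* if there are $K$, $\tau_0>0$ and a finite measure $\nu$ with the following property. For every $\delta>0$ there is $c_\delta>0$ such that, for all $v$, all $z$ and all $\tau<\min(t,\tau_0)$,
$$X_v(z,\tau)>\delta\quad\Longrightarrow\quad\nu(Q(z,\tau))\ge c_\delta\tau .$$
A *blow-up* at $z$ is a locally uniform limit of $(h(z+\lambda_n\cdot)-h(z))/\lambda_n$, where $\lambda_n\downarrow0$.

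**Lemma 2.2.** Let $h$ be tame.

1. At almost every time there are countably many bad points. In particular, $h_t+f(h_x)=0$ almost everywhere.
2. At almost every point of a Lipschitz graph $\Gamma=\{x=\gamma(t)\}$, every blow-up has $X_v=0$ for all $v$ and all boxes that miss the tangent line. Hence it has no bad point off that line.
3. If $f$ is strictly concave, then $h$ is regular.

*Proof.* (1) By (∗) and (2.1), at almost every time only finitely many points have defect above $1/n$. The equation holds at each point of differentiability that is not bad.

(2) The restriction of $\nu$ to the complement of $\Gamma$ has upper one-dimensional density zero at $\mathcal H^1$-almost every point of $\Gamma$ [AFP, Thm. 2.56]. At such a point, the rescaled boxes in question have $\nu$-measure $o(\lambda_n)$. Now use tameness and (∗).

(3) By Lemma 2.1, it suffices to consider a bad point $z\in\Gamma$ at which (2) holds and both $c=\gamma'(t)$ and $k=\frac d{dt}h(t,\gamma(t))$ exist. Put $\ell(v)=cv-k$, and let $\Pi_v$ be the linear function with gradient $(-\ell(v),v)$. Every blow-up $\hat h$ agrees with every $\Pi_v$ on the tangent line. Every sub- or supergradient at $z$ is the gradient of some $\Pi_v$.

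On one of the two half-planes, let $\Pi_{v^*}$ be the lowest of these functions above $\hat h$, and $\Pi_{v_*}$ the highest below $\hat h$. Choose points at which the extremal slope $v^*$ is approached. Translate along the line and dilate so as to move them to $(0,\pm1)$, and pass to a limit. The limit retains the property in (2), and $\Pi_{v^*}$ touches it from above off the line. The same argument applies to $v_*$. Therefore
$$(f-\ell)(v^*)\le0\le(f-\ell)(v_*).$$

If $p$ is a subgradient at $z$, then $p_2$ lies between the values $v_*$ of the two half-planes. Concavity gives $(f-\ell)(p_2)\ge0$, so $p$ contributes no defect.

Hence $z$ has a supergradient with $(f-\ell)(p_2)>0$. On each half-plane, $v^*$ lies between $v_*$ and $p_2$. Concavity forces $v^*=v_*$, and this value is a zero of $f-\ell$. It is the zero below $p_2$ on the right, and the zero above $p_2$ on the left. All blow-ups are therefore the same wedge, so $z$ is a jump. ∎

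We also record an elementary estimate. Let $G$ be Lipschitz with $|G_t|\le L|G_x|$, and let $I=[x-L\tau,x+L\tau]$. If $G(t-\tau,\cdot)=0$ on $I$, then
$$|G(t,x)|\le\tfrac32 m,\qquad m=\operatorname*{ess\,sup}_{t-\tau<s<t}\int_I|G_x(s,y)|\,dy . \tag{2.2}$$
Indeed, on $I$ the mean of $G(t,\cdot)$ has modulus at most $m/2$, and its oscillation is at most $m$.

### 2.2 General fluxes

**Proposition 2.3.** If $H(h)<\infty$, then $h$ is regular and $J(h)\le H(h)$.

*Proof.* We have $\|\rho_v^+\|<\infty$ for almost every $v$. Choose a countable dense set $V=\{v_n\}$ of such values.

*Step 1: localization in the height.* Let $g=g_v$, where $\|\rho_v^+\|<\infty$. Then $|g_t|\le L|g_x|$. The bounded vector field $(|g_x|,-\operatorname{sgn}(g_x)g_t)$ has divergence $2\rho_v$ and is orthogonal to $\nabla g$. For $0\le\beta\in C^1_b$, its product with $\beta(g)$ therefore has divergence $2\beta(g)\rho_v$.

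Let $I$ be a compact interval, and let $I'$ be $I$ enlarged by $L(t-s)$ on both sides. Integration over the trapezoid with these bases gives
$$\int_I\beta(g)|g_x|(t,y)\,dy\le\int_{I'}\beta(g)|g_x|(s,y)\,dy+2\int_{[s,t]\times I'}\beta(g)\,d\rho_v^+ . \tag{2.3}$$
This holds first when $s<t$ are Lebesgue points of $u:(0,T)\to L^1$. The left side is a total variation, so lower semicontinuity extends it to every $t\in(s,T)$.

Let $G$ be $(g-b)^+$ or $(b-g)^+$, and suppose $G=0$ on $\{s\}\times I'$, for any $s>0$. Approximate $s$ from above by Lebesgue points, and approximate the indicator of the open half-line from inside. This gives
$$\int_I|G_x(t,y)|\,dy\le2\rho_v^+([s,t]\times I'). \tag{2.4}$$

*Step 2: tameness.* Take $K=2L$. By (2.2) and (2.4),
$$\tau X_v(z,\tau)\le3\rho_v^+(Q(z,\tau)).$$
Also $|X_v-X_{v'}|\le3L|v-v'|$, so for each $\delta$ finitely many values in $V$ suffice. Hence $h$ is tame, with $\nu=\sum_n2^{-n}\rho_{v_n}^+/(1+\|\rho_{v_n}^+\|)$.

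*Step 3: a Sturm-type property.* Fix $v\in V$, a Lebesgue time $s$ and an interval $I$. The right side of (2.3) is at most $\int\beta\,d\mathsf m$, for a finite measure $\mathsf m$ on $\mathbb R$ that does not depend on $t$.

If $g_v(t,\cdot)-b$ changes sign $n$ times on $I$, the left side of (2.3) is at least $n\int\beta$ for all $\beta$ supported near $b$. So $\mathsf m$ has lower derivative at least $n$ at $b$. Consequently there is a null set $Z_v\subset\mathbb R$ with the following property: for $b\notin Z_v$ and *every* $t\in(0,T)$, the function $g_v(t,\cdot)-b$ changes sign finitely often on bounded intervals.

*Step 4: traces.* Let $\gamma$ be Lipschitz. The derivative of a Lipschitz function vanishes almost everywhere on the preimage of a null set. So for almost every $t$ and all $v\in V$,
$$g_v(t,\gamma(t))\in Z_v\quad\Longrightarrow\quad\tfrac d{dt}h(t,\gamma(t))-v\gamma'(t)+f(v)=0 .$$
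If $v$ lies strictly between the lower and upper right derivatives of $h(t,\cdot)$ at $\gamma(t)$, the condition on the left holds. Since $f$ is affine on no interval, the right derivative $u^+(t)$ exists for almost every $t$. So does the left derivative $u^-(t)$.

By the theorems of Egorov and Lusin, almost every $t$ is a density point of a set on which these difference quotients converge uniformly and $u^\pm$ are continuous. We may also assume that $\gamma$ and $h(\cdot,\gamma(\cdot))$ are differentiable at $t$. Since $h$ is Lipschitz, the blow-up at $(t,\gamma(t))$ is then unique. It is linear on each side of the tangent, with slopes $u^\pm(t)$. By Lemma 2.2(2), its time derivatives are $-f(u^\pm(t))$. So the point is a jump or a point of differentiability. Lemmas 2.1 and 2.2(1) now show that $h$ is regular.

*Step 5: the cost.* Let $z=(t,x)$ be a jump with $u^->u^+$; the other case is symmetric. Take $v$ with $r(v)>0$ and $\|\rho_v^+\|<\infty$. To first order, $g_v$ increases along the axis at rate $r(v)$, and decreases linearly away from the axis.

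Fix $0<\eta<r(v)$. Apply (2.4) with $s=t-\tau$, $I=[x-M\tau,x+M\tau]$ and
$$G=\big(g_v-g_v(z)+(r(v)-\eta)\tau\big)^+ .$$
For $M$ large and then $\tau$ small, $G$ vanishes on $\{s\}\times I'$ and at both ends of $\{t\}\times I$. Hence $\rho_v^+([t-\tau,t]\times I')\ge(r(v)-\eta)\tau$. Fatou's lemma in $v$, and (2.1) for the measure $\int\frac D\sigma\rho_v^+\,dv$, give $J\le H$. ∎

### 2.3 A single entropy

**Proposition 2.4.** Let $f=\sigma=v(1-v)$ and $D=1$. If $I_{JV}(h)<\infty$, then $h$ is regular and $J(h)\le I_{JV}(h)$.

*Proof.* Let $\mu=\mathsf s(u)_t+\mathsf q(u)_x$, and take $L=1$, $K=2$. By continuity it suffices to check tameness for $v\in(0,1)$. Concavity gives $(\partial_t+f'(v)\partial_x)g_v\ge0$. So $g_v(z)$ is never below the minimum of $g_v$ on the base.

For the maximum, put
$$\eta(u)=\mathsf s(u)-\mathsf s(v)-\mathsf s'(v)(u-v),\qquad q(u)=\int_v^u\eta'f'.$$
Then $\eta(u)_t+q(u)_x=\mu$, $|q|\le\eta$ and $\eta\ge2(u-v)^2$. Since $\eta'$ increases and $f'$ decreases, Chebyshev's integral inequality gives
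$$(\eta,q)\cdot\nabla g_v=(u-v)\int_v^u\eta'f'-\int_v^u\eta'\int_v^uf'\le0 .$$
(A sign of this kind also underlies [DOW2].)

Let $b$ be the maximum of $g_v$ on the base, and let $G=(g_v-b)^+$. Then $(G\eta)_t+(Gq)_x\le G\mu^+$, and $G\le\tau$ on $Q=Q(z,\tau)$. Integration over a trapezoid gives, at almost every time in $[t-\tau,t]$,
$$2\int_{x-\tau}^{x+\tau}GG_x^2\,dy\le\tau\mu^+(Q).$$
Cauchy–Schwarz and (2.2), applied to $G^{3/2}$, yield $G(z)^3\le C\tau^2\mu^+(Q)$. So $h$ is tame, and it is regular by Lemma 2.2(3).

At a jump, the rescalings of $(u,f(u))$ converge weakly to $(W_x,f(W_x))$. Since $f$ is quadratic, the rescalings of $u$ converge in $L^2_{loc}$. Hence those of $\mu$ converge in distributions to $\mathcal C(W)\,dt$ on the axis, and
$$\liminf_{\tau\to0}\tau^{-1}\mu^+(Q(z,\tau))\ge\mathcal C(W).$$
Now apply (2.1). ∎

## 3. Steering a solution along a regular path

Fix $\delta\in(0,1)$ and $R\ge2$. Let $W_1,\dots,W_k$ be wedges with axes $x=\chi_i(t)$, where $k=0$ is allowed, and let $e(t)\ge0$ be bounded and measurable. We say that these wedges *model* $h$ on $[t_0,t_0+\tau]$ with error $e$ if both of the following hold.

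- **(a)** The strips $|x-\chi_i(t)|\le R\tau$ and their integer translates are disjoint, and $|h-W_i|\le\delta\tau/4$ on the $i$-th strip.
- **(b)** For almost every $t$, outside the strips $|x-\chi_i(t)|\le\tau/2$ there are countably many bad points, and every corner there has defect at most $e(t)$.

**Lemma 3.1.** Let $h$ be regular with $J(h)<\infty$. Then $[0,T]$ has a finite partition into intervals of arbitrarily small lengths $\tau_n$, on each of which $h$ is modelled by wedges $W_{n,i}$, such that
$$\sum_n\tau_n\sum_i\mathcal C(W_{n,i})\le J(h)+\delta,\qquad\int_0^Te\,dt\le C_h\delta .$$

*Proof.* The function $r$ is $2L$-Lipschitz, so the cost of a jump with defect above $\delta$ is bounded below by a positive constant. Hence at almost every time there are finitely many such jumps. Assign to each of them the least index $k$ for which $\gamma_k$ passes through it. Let $\mathcal S(t)$ be the resulting finite set of indices.

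Almost every $t_0$ has the following properties:

- it is a density point of $\{t:\mathcal S(t)=\mathcal S(t_0)\}$;
- it is a Lebesgue point of the integrand of $J$;
- all the functions $\gamma_k$ and $h(\cdot,\gamma_k(\cdot))$ are differentiable at $t_0$.

Take the wedges of the jumps indexed by $\mathcal S(t_0)$. Among lines through a point of its axis, a wedge is affine only along the axis. So each of these curves $\gamma_k$ is tangent to the corresponding axis.

For small $\tau$, conditions (a) and (b) now hold on $[t_0,t_0+\tau]$. We take $e=\delta$ where $\mathcal S(t)=\mathcal S(t_0)$, and $e$ equal to the uniform bound on the defect elsewhere. For small $\tau$ we also have $\int e\le2\delta\tau$, and $\tau\sum_i\mathcal C(W_i)$ exceeds the contribution of this interval to $J$ by at most $\delta\tau/T$.

By Vitali's theorem, finitely many disjoint such intervals cover all of $[0,T]$ except a set of measure at most $\delta$. Subdivide the remaining intervals as needed. On them, use no wedges and the uniform bound for $e$. ∎

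**Lemma 3.2.** Suppose $W_1,\dots,W_k$ model a path $h$ on $[t_0,t_0+\tau]$. There are bounded controls $\psi_\varepsilon$, determined by $\delta$ and the wedges, such that for small $\varepsilon$
$$\frac1{4\varepsilon}\iint\psi_\varepsilon^2\le\tau\sum_i\mathcal C(W_i),$$
and the following holds. Let $w$, with $w-h$ periodic, solve either (1.3) with control $\psi_\varepsilon$, or (1.1) with the additional drift $a(u)\,j*\psi_\varepsilon$. Then, with probability tending to one,
$$\sup_{t\in[t_0,t_0+\tau]}\|w(t)-h(t)\|_\infty\le\|w(t_0)-h(t_0)\|_\infty+6L\delta\tau+\int_{t_0}^{t_0+\tau}e\,dt .$$

*Proof.* Extend the coefficients to $\mathbb R$ so that $f$ is $L$-Lipschitz, $A$ is Lipschitz and strictly increasing, and $a=0$ outside $[0,1]$. Write
$$\mathcal L\phi=\phi_t+f(\phi_x)-\varepsilon A(\phi_x)_x-a(\phi_x)\psi_\varepsilon .$$

*Step 1: the control.* Consider one wedge, and put $\xi=x-\chi(t)$. Let $U$ be continuous and monotone, equal to $u^-$ on $(-\infty,0]$ and to $u^+$ on $[y_*,\infty)$, with
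$$A(U)'=\iota\,(|r(U)|+\delta)\quad\text{on }(0,y_*).$$
It is obtained by inverting the primitive of $D/(|r|+\delta)$. Set
$$P(t,x)=W(t,\chi(t))+\int_0^\xi U(y/\varepsilon)\,dy,\qquad\Psi=-2\iota\,\frac{(r(U)-\delta)^+}{a(U)},$$
with $\Psi=0$ where $r(U)\le\delta$. Since $r$ vanishes at $0$, $1$ and $u^\pm$, the function $\Psi$ is continuous and compactly supported.

Let $\psi_\varepsilon$ be the periodized sum of the functions $\Psi(\xi/\varepsilon)$ over all the wedges. Their supports are disjoint for small $\varepsilon$. Each costs, per unit time,
$$\frac14\int\Psi^2\,dy=\int_0^1\frac{((r-\delta)^+)^2}{\sigma}\,\frac{D}{|r|+\delta}\,dv\le\mathcal C(W).$$
By (1.2), $\|j*\psi_\varepsilon-\psi_\varepsilon\|_\infty\to0$.

We have $P=W+O(\varepsilon)$ and $P_t=-\ell(U)$. Hence
$$P_t+f(P_x)-\varepsilon A(P_x)_x=-\iota\big(2r^+(U)+\delta\mathbf 1_{0<\xi<\varepsilon y_*}\big),$$
and so $|\mathcal LP|\le3\delta$ on the strip.

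On $|\xi|\le2\tau$ define
$$\bar P=P+\omega(\xi),\qquad\omega(\xi)=\frac\delta\tau\big((|\xi|-\tau)^+\big)^2-\frac{\delta\tau}2 .$$
Where $\omega'\neq0$, the function $P$ is affine, $\psi_\varepsilon=0$, and $|\omega'|\le2\delta$. Thus $\mathcal L\bar P\ge-3L\delta$ for small $\varepsilon$.

*Step 2: away from the axes.* Put $\lambda=\delta\tau/8$, and take the usual inf-convolution
$$\tilde h(t,x)=\min_y\Big[h(t,y)+\frac{(x-y)^2}{2\lambda}\Big].$$
It is Lipschitz and satisfies $h-\lambda\le\tilde h\le h$. Minimizers obey $|x-y|\le\lambda$. Moreover $\tilde h_{xx}\le1/\lambda$, so $A(\tilde h_x)_x\le C/\lambda$.

Suppose $\tilde h$ is differentiable at $(t,x)$, and let $y$ be a minimizer. Then $\nabla\tilde h(t,x)$ is a subgradient of $h$ at $(t,y)$, and $x=y+\lambda\tilde h_x(t,x)$. So a point $(t,y)$ that is not a corner arises from at most one such $x$. Countably many bad points that are not corners therefore affect only a null set of $x$. By (b),
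$$\mathcal L\tilde h\ge-e(t)-O(\varepsilon)\quad\text{where }|x-\chi_i(t)|>3\tau/4\text{ for all }i .$$

*Step 3: gluing.* By (a), for small $\varepsilon$ we have $\bar P<\tilde h$ when $|\xi|\le\tau$, and $\bar P>\tilde h$ near $|\xi|=2\tau$. Define $\bar h=\min(\tilde h,\bar P)$ on each strip $|\xi|\le2\tau$ and $\bar h=\tilde h$ elsewhere, keeping $\bar h-h$ periodic. Then $\bar h$ is Lipschitz and $h-\delta\tau\le\bar h\le h$. For almost every $t$,
$$\mathcal L\bar h\ge-e(t)-3L\delta\quad\text{in }\mathcal D'(\mathbb T). \tag{3.1}$$

To see that the inequality passes to the minimum of two functions $\phi_1,\phi_2$, test their inequalities with $\varphi\,\theta(\phi_2-\phi_1)$ and $\varphi\,(1-\theta(\phi_2-\phi_1))$, respectively. Here $\varphi\geq0$, and $\theta$ is a smooth nondecreasing approximation of $\mathbf 1_{(0,\infty)}$. The term containing $\theta'$ has the favourable sign because $A$ is increasing.

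*Step 4: comparison.* Put $\bar u=\bar h_x$ and, for a constant $\Lambda\geq1$,
$$\zeta=w-\bar h-\max_x(w-\bar h)(t_0)-\int_{t_0}^t(e+4L\delta)\,ds,\qquad Y_t=\int_{\mathbb T}\exp(\Lambda\zeta/\varepsilon)\,dx .$$
Apply Itô's formula, use (3.1), and integrate the viscous terms by parts. The drift of $Y$ is at most $\frac\Lambda\varepsilon\int\exp(\Lambda\zeta/\varepsilon)\,\Xi\,dx$, where
$$\Xi=L|u-\bar u|+\|\psi_\varepsilon\|_\infty|a(u)-a(\bar u)|-\Lambda(u-\bar u)(A(u)-A(\bar u))-L\delta+o(1).$$
The term $o(1)$ is bounded by a constant times
$$\Lambda\|A_\varepsilon-A\|_\infty+\|j*\psi_\varepsilon-\psi_\varepsilon\|_\infty+\Lambda\kappa\|j\|_2^2/\varepsilon ,$$
where we normalize $A_\varepsilon(0)=A(0)$. It is absent for (1.3).

The norm $\|\psi_\varepsilon\|_\infty$ does not depend on $\varepsilon$, $a$ is uniformly continuous, and $A$ is strictly increasing. So we can fix $\Lambda$ such that $\Xi\le0$ for all small $\varepsilon$. Then $Y$ is a nonnegative supermartingale with $Y_{t_0}\le1$, and $\mathbb P(\sup Y>1/\varepsilon)\le\varepsilon$.

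Since $\zeta$ is uniformly Lipschitz in $x$, we have $Y_t\ge c\varepsilon\exp(\Lambda\max_x\zeta/\varepsilon)$. Thus $\sup\zeta\le C\varepsilon\log(1/\varepsilon)$ with probability at least $1-\varepsilon$. This is the required bound on $w-h$.

The bound on $h-w$ follows in the same way, with the same control. Use the sup-convolution, the functions $P-\omega$, and maxima. ∎

Equation (1.3) has a solution for every bounded $\psi$ and every initial density with values in $[0,1]$. To construct one, smooth the data and make $D$ positive, keeping $a(0)=a(1)=0$. The maximum principle gives $0\le u\le1$. Testing with $A(u)$ bounds $A(u)$ in $L^2H^1$, and hence $u_t$ in $L^2H^{-1}$. These bounds give compactness in $L^1$, so we can pass to the limit.

Concatenating Lemma 3.2 over the partition of Lemma 3.1 gives the following.

**Corollary 3.3.** Let $h\in\mathcal X$ be regular with $J(h)<\infty$, and let $\delta\in(0,1)$. There are deterministic controls with $\frac1{4\varepsilon}\|\psi_\varepsilon\|_2^2\le J(h)+\delta$ for which the controlled solutions satisfy $\|w-h\|_\infty\le C_h\delta$ with probability tending to one.

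## 4. Proofs of Theorems 1 and 2

Call a family of laws *exponentially totally bounded* if, for all $\delta,R>0$, some finite union of $\delta$-balls eventually has probability at least $1-e^{-RN}$. In a complete space, this reduces the upper bound for closed sets to the upper bound for shrinking balls. Indeed, a closed set of finite exponential rate then contains nested closed subsets with the same rate and with diameters tending to zero.

We use Itô's formula for functions of $u$ whose second derivative is supported in a compact set $\mathcal K\subset(0,1)$. There $u_x$ means $A_\varepsilon(u)_x/D_\varepsilon(u)$. The formula is justified by mollifying $u$ to $u_n$ at scale $1/n$. The only point that needs checking is that $\mathbf 1_{\mathcal K}(u_n)\partial_xu_n$ is bounded in $L^2$.

At almost every time, $u$ is continuous. If $u_n(x)\in\mathcal K$, the range of $u$ on $I=[x-\frac1n,x+\frac1n]$ is an interval that meets $\mathcal K$. Hence
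$$|\partial_xu_n(x)|\le Cn\operatorname*{osc}_Iu\le C'n\operatorname*{osc}_IA_\varepsilon(u)\le C'n\int_I|A_\varepsilon(u)_x|,$$
which gives the bound.

**Step 1: entropy estimates.** This step follows [M]. Let $\phi(v,t,x)$ be smooth and compactly supported in $v\in(0,1)$, with $0\le\phi\le(1-\delta)D/\sigma$. Put
$$\vartheta=\int_0^u\phi\cdot(u-v)\,dv,\qquad\Theta=\int_0^u\phi\cdot(f(u)-f(v))\,dv,\qquad Z=\phi(u,t,x)u_x+\vartheta_{ux}.$$
Subscripts on $\vartheta$ and $\Theta$ denote partial derivatives. Define
$$P_\phi(w)=\Big[\int\vartheta\,dx\Big]_{t=0}^{t=T}-\iint(\vartheta_t+\Theta_x).$$
Itô's formula gives
$$P_\phi(w)=-\varepsilon\iint Z\,A_\varepsilon(u)_x+\kappa\iint\phi\,\big(\|j\|_2^2\,a'(u)^2u_x^2+\|j'\|_2^2\,\sigma(u)\big)+M_T,$$
where $M$ is a local martingale with
$$\tfrac N2\langle M\rangle_T\le\varepsilon\iint\sigma Z^2\le(1-\tfrac\delta2)\,\varepsilon\iint\phi Du_x^2+O(\varepsilon).$$
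Integration by parts shows that $\varepsilon\iint\vartheta_{ux}A_\varepsilon(u)_x=O(\varepsilon)$. Using (1.2), we obtain
$$P_\phi(w)+\tfrac\delta4\,\varepsilon\iint\phi Du_x^2\le M_T-\tfrac N2\langle M\rangle_T+o(1), \tag{4.1}$$
with a deterministic $o(1)$.

Since $\mathbb E\exp(NM_T-\frac{N^2}2\langle M\rangle_T)\le1$, it follows that
$$\mathbb E\,e^{NP_\phi(w)}\le e^{o(N)}. \tag{4.2}$$
If we choose $\phi=\phi(v)$ positive on $\mathcal K$, then $P_\phi$ is bounded, and (4.1) gives
$$\mathbb E\,e^{cN\mathcal D}\le e^{CN},\qquad\mathcal D=\varepsilon\iint\mathbf 1_{\mathcal K}(u)\,u_x^2 . \tag{4.3}$$

**Step 2: the equation.** For smooth periodic $\varphi(x)$,
$$\int\varphi\Big(w(t)-h_0+\int_0^tf(u)\,ds\Big)dx=O(\varepsilon)+M_t,\qquad\langle M\rangle_T=O(\varepsilon/N).$$
So the supremum in $t$ of the modulus of the left side exceeds any fixed positive number with superexponentially small probability. This proves the local upper bound at every $h$ that does not solve $h_t+f(h_x)=0$. Since $w$ is 1-Lipschitz in $x$, it also gives exponential total boundedness in the uniform norm.

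If $h$ solves the equation and $\phi$ vanishes near $t=0$ and $t=T$, then $P_\phi(h)=\int\rho_v(\phi(v,\cdot))\,dv$. The function $v\mapsto\|\rho_v^+\|$ is a supremum of countably many continuous functions $v\mapsto\rho_v(\varphi_n)$. A partition of unity in $v$ therefore shows that $H(h)=\sup P_\phi(h)$, over all such $\phi$ and all $\delta$.

These functionals $P_\phi$ are continuous on $\mathcal X$. Hence $H$ is lower semicontinuous, and (4.2) gives the local upper bound with rate $H$.

**Step 3: strong compactness.** We use an interaction functional, a quantitative form of Tartar's compensated compactness; compare [GP]. Define
$$\Delta_\eta(v,v')=(v-v')\int_{v'}^v\eta'f'-(\eta(v)-\eta(v'))(f(v)-f(v')).$$
By Cauchy–Schwarz, $\Delta_f>0$ off the diagonal. Fix $\delta>0$. By approximating $f'$ in $L^1$, we find $\eta$ with $\eta'\in C_c^\infty(0,1)$ such that
$$|v-v'|\le\delta+C_\delta\Delta_\eta(v,v').$$

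Let $\mathcal K=\operatorname{supp}\eta'$. Write $u^y=u(\cdot+y)$ and $d=w-w^y$, so that $|d|\le y$ for $y>0$. Apply Itô's formula to $\int(\eta(u)-\eta(u^y))\,d\;dx$, a quantity bounded by $Cy$. The transport terms give $\iint\Delta_\eta(u,u^y)$. Up to exchanging $u$ and $u^y$, the other drift terms are these:

- The terms containing $\eta''$ carry a factor $d$. They contribute at most $Cy(1+\mathcal D)$.
- The remaining viscous terms are $-\varepsilon\eta'(u)u_x\,[(u-u^y)D_\varepsilon(u)+A_\varepsilon(u)-A_\varepsilon(u^y)]$. They contribute at most $C\sqrt{\varepsilon\mathcal D}$.
- The cross variation has density at most $C\kappa(\|j\|_2^2\mathbf 1_{\mathcal K}(u)|u_x|+\|j\|_2\|j'\|_2)$. It contributes $o(1)(1+\mathcal D)$.

Average over $y\in(0,y_0)$, and put $\mathsf Au=y_0^{-1}\int_0^{y_0}u^y\,dy=(w^{y_0}-w)/y_0$. We obtain
$$\|u-\mathsf Au\|_{L^1}\le T\delta+(Cy_0+o(1))(1+\mathcal D)+|M_T|,\qquad\langle M\rangle_T\le\frac CN(\varepsilon+y_0^2\mathcal D),$$
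where $C$ depends on $\delta$ but not on $y_0$. Now use (4.3) and the exponential martingale inequality. For every $R$, all sufficiently small $y_0$, and then all small $\varepsilon$,
$$\mathbb P\big(\|u-\mathsf Au\|_{L^1}>(T+1)\delta\big)\le e^{-RN}. \tag{4.4}$$
The function $\mathsf Au$ depends continuously on $w$ in the uniform norm. So the laws are exponentially totally bounded in $\mathcal X$, and the upper bound of Theorem 1 follows.

**Step 4: the lower bound.** Let $H(h)<\infty$. By Proposition 2.3, Corollary 3.3 applies, with $J(h)\le H(h)$. Let $\mathbb Q$ be the measure under which $B$ has drift $\psi_\varepsilon/\sqrt{2\kappa}$. Its entropy relative to $\mathbb P$ is
$$\frac{\|\psi_\varepsilon\|_2^2}{4\kappa}\le N(H(h)+\delta).$$
Under $\mathbb Q$, the process $w$ solves the controlled equation, so $\mathbb Q(\|w-h\|_\infty\le C_h\delta)\to1$. We use the entropy inequality
$$\mathbb Q(E)\log\frac1{\mathbb P(E)}\le\operatorname{Ent}(\mathbb Q|\mathbb P)+\log2 . \tag{4.5}$$
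Letting $\delta\to0$, it gives the lower bound $-H(h)$ for every uniform neighbourhood of $h$. Estimate (4.4), with $R>H(h)$ and $y_0$ small, extends this to neighbourhoods in $\mathcal X$.

The lower bound and exponential total boundedness imply that the level sets of $H$ are totally bounded. They are closed, hence compact. This proves Theorem 1. ∎

**Proof of Theorem 2.** Let $w$ solve (1.3) with $\frac1{4\varepsilon}\|\psi\|_2^2\le I$. Repeat Steps 1–3 with $\kappa=0$. Each martingale is replaced by an integral $\iint Z\,a(u)\psi$, where $Z$ is the corresponding integrand. This integral satisfies
$$\Big|\iint Z\,a(u)\psi\Big|\le2\sqrt I\,\Big(\varepsilon\iint\sigma Z^2\Big)^{1/2}\le I+\varepsilon\iint\sigma Z^2 .$$
Step 1 gives $P_\phi(w)\le I+o(1)$ and $\mathcal D\le C$. In Step 2 the new term is $O(\sqrt\varepsilon)$, and in Step 3 it is $O(\sqrt\varepsilon+y_0)$. This proves precompactness and the Γ-liminf inequality.

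Now let $h$ be regular with $J(h)<\infty$. Corollary 3.3 and a diagonal argument give $w^\varepsilon\to h$ uniformly, with $\limsup H_\varepsilon(w^\varepsilon)\le J(h)$. By precompactness, the convergence holds in $\mathcal X$. With Proposition 2.3, this is the Γ-limsup inequality. ∎

The two inequalities just proved also give
$$H(h)\le J(h)\quad\text{for every regular }h\in\mathcal X. \tag{4.6}$$
In particular, $H=J$ whenever $H$ is finite.

## 5. Proof of Theorem 3

Now $f=\sigma=v(1-v)$ and $D=1$. Only wedges with $u^->u^+$ have positive defect or cost. Their cost is at most 1, since $r\le f$.

Because $\mathsf s''=1/\sigma$, we have $I_{JV}\le H$. Proposition 2.4 and (4.6) give the reverse inequality. Thus $I_{JV}=H$, and by Theorem 2 its level sets are compact.

### 5.1 Basic properties

Attach to each $x\in\frac1N\mathbb Z$, periodically, two Poisson clocks of rates $(1+\alpha)N$ and $\alpha N$. When they ring, replace $h(x)$ by, respectively,
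$$\max\{h(x-\tfrac1N),\,h(x+\tfrac1N)-\tfrac1N\}\qquad\text{or}\qquad\min\{h(x-\tfrac1N)+\tfrac1N,\,h(x+\tfrac1N)\}.$$
This constructs ASEP. The rules also make sense for any real profile with slopes in $[0,1]$.

**(A1) Monotonicity.** The rules preserve order and commute with the addition of constants. Hence they contract the uniform norm.

**(A2) Finite speed.** Influence travels only along time-ordered chains of rings at consecutive sites. In a time interval of length $\tau$, call such a chain *long* if it has at least $(K-1)\tau N$ rings. The probability that one exists is at most
$$2N\,\mathbb P\big(\mathrm{Poisson}((1+2\alpha)\tau N)\ge(K-1)\tau N\big).$$
The exponential rate of this bound tends to infinity with $K$.

Together with (A1), this gives *stability*. If initial profiles with periodic slopes are close enough on $[0,1]$, their evolutions stay close there, outside an event of arbitrarily large exponential rate. So we may start $h^N$ from $h_0$ itself.

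From now on, fix $K\ge4$ such that the probability above is at most $e^{-2N\tau}$ for large $N$.

**(A3) Compactness.** Suppose the height moves by $8(1+2\alpha)\tau$ somewhere during a given time interval of length $\tau$. Then each of order $N$ neighbouring sites rings at least four times its mean number of times. This has probability at most $e^{-cN^2}$. Using a time grid, we see that $h^N$ is superexponentially close to a fixed compact set of paths.

**(A4) Hydrodynamics.** For ASEP on $\mathbb Z$, started from a product measure with an integrable profile, the empirical density converges in probability to the entropy solution [R]. For compactly supported profiles the height is the mass to the left, so it converges too. By (A1)–(A3), heights on the ring therefore converge uniformly in probability to the entropy solution for times up to $\tau_0=1/(20K)$.

**(A5) Counting and reversal.** Counting measure on configurations is invariant. Its time reversal is ASEP with the two rates exchanged.

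Let $S(\phi)=\int_0^1\mathsf s(\phi')\,dx$, which is lower semicontinuous. Consider the configurations whose height lies, modulo constants, in a given set. By Mogulskii's theorem [DeZ, Thm. 5.1.2], their number is at most $e^{-N\inf S+o(N)}$ if the set is compact, and at least $e^{-N\inf S+o(N)}$ if it is open. The infimum is taken over the set.

### 5.2 One wedge

The next lemma identifies cost with entropy gain by time reversal, in the spirit of Onsager–Machlup and of [J, V].

**Lemma 5.1.** Let $z=(t,x)$ and $\tau\le\tau_0$. Let $W$ be either a plane with gradient $(-f(v),v)$, or a wedge with $u^->u^+$ and axis through $z$. Start $w^N$ from $W(t-\tau,\cdot)$ at time $t-\tau$. In (1) and (2), use only the clocks in $Q=Q(z,\tau)$.

1. For a plane,
$$\limsup\tfrac1N\log\mathbb P\big(|w^N(z)-W(z)|\ge\delta\tau\big)\le-\tau\min(1,\delta^2/K).$$
2. For a wedge,
$$\limsup\tfrac1N\log\mathbb P\big(w^N(z)\ge W(z)-\delta\tau\big)\le-\tau(\mathcal C(W)-o_\delta(1)),$$
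where $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $\tau$.
3. For a wedge, use the clocks with $|y-x|\le2K\tau$. Then for every $\theta>0$,
$$\liminf\tfrac1N\log\mathbb P\big(|w^N-W|\le\theta\text{ on }[t-\tau,t]\times[x-3\tau,x+3\tau]\big)\ge-\tau\mathcal C(W).$$

*Proof.* We first complete $W$ to a solution $\phi$ on the ring. For a plane, take $\phi=W$, $u^\pm=v$ and $\mathcal C=0$.

For a wedge, let $\phi(t,\cdot)=W(t,\cdot)$ on $|y-x|\le6K\tau$. Let its slope increase linearly from $u^+$ to $u^-$ on the remaining arc. Solve backward in time by characteristics, which spread out on that arc, and keep the jump on the axis. Then on $[t-\tau,t]$:

- $\phi=W$ for $|y-x|\le5K\tau$;
- the time reversal of $\phi$ is an entropy solution for the flux $-f$;
- the forward entropy solution from $\phi(t-\tau)$ equals $\phi$ for $|y-x|>2\tau$;
- $S(\phi(t))-S(\phi(t-\tau))=\tau\mathcal C(W)$.

Let $\phi^N$ start from $\phi(t-\tau)$ and use all the clocks.

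*Parts (1) and (2).* Start ASEP from the uniform law on a set $\mathcal A_0$ of configurations. By invariance, it ends in a set $\mathcal A_1$ with probability at most $|\mathcal A_1|/|\mathcal A_0|$. Take for these sets small neighbourhoods of $\phi(t-\tau)$ and of a compact set $\mathcal F$ of profiles. Stability and (A5) give
$$\limsup\tfrac1N\log\mathbb P(\phi^N(t)\in\mathcal F)\le S(\phi(t-\tau))-\inf_{\mathcal F}S. \tag{5.1}$$

Let $E$ be the event to be bounded. Unless $Q$ contains a long chain, $w^N(z)=\phi^N(z)$.

Let $O$ be the event that there is no long chain outside $Q$, and that the process from $\phi(t-\tau)$ with the clocks of $Q$ switched off ends within $\theta$ of $\phi(t)$ on the arc $|y-x|\ge3K\tau$. On $O$, the process $\phi^N$ ends within $\theta$ of $\phi(t)$ there too. The event $O$ is independent of $E$, and $\mathbb P(O)\to1$ by (A2) and (A4). Hence $\mathbb P(E)\le2\mathbb P(E\cap O)$ for large $N$.

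Apply (5.1) and let $\theta\to0$. Apart from an error $2e^{-2N\tau}$, it remains to minimize $S$ over profiles that equal $\phi(t)$ on that arc and obey the constraint of $E$ at $x$. Write the value of such a profile at $x$ as $W(z)+3K\tau b$. By Jensen's inequality, its entropy is at least
$$S(\phi(t))+3K\tau\big[\mathsf s(u^-+b)+\mathsf s(u^+-b)-\mathsf s(u^-)-\mathsf s(u^+)\big].$$
In case (1), $|b|\ge\delta/(3K)$, and the bracket is at least $4b^2$. In case (2), $b\ge-\delta/(3K)$, and the bracket is nonnegative for $b\ge0$ and tends to $0$ as $b\to0$. Both claims follow.

*Part (3).* Let $\mathcal A_0$ be the set of configurations within $\theta'$ of $\phi(t-\tau)$, modulo constants. Let $\mathcal A_1$ be the set of those in a much smaller neighbourhood of $\phi(t)$. By (A4) and stability, from each element of $\mathcal A_1$ the reversed process follows $\phi$ backward within $\theta'$, with probability at least $1/2$.

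By time reversal, there is an element of $\mathcal A_0$ from which ASEP follows $\phi$ within $\theta'$, modulo one constant, with probability at least $|\mathcal A_1|/(2|\mathcal A_0|)$. Let $\theta'\to0$, and use (A5) and stability. This gives
$$\liminf\tfrac1N\log\mathbb P(\|\phi^N-\phi\|_\infty\le\theta)\ge-\tau\mathcal C(W).$$
Since $\mathcal C(W)\le1$, long chains are negligible in comparison, and (3) follows. ∎

### 5.3 Locating the cost

**Lemma 5.2.** Let $\mathbb Q_N$ be laws of the clocks with $\operatorname{Ent}(\mathbb Q_N|\mathbb P)\le N(I+o(1))$. Along a subsequence there is a measure $\nu$ on space-time, of mass at most $I$, with the following property. If the events $E_N$ depend only on the clocks in a compact set $\Sigma$, and $\mathbb P(E_N)\le e^{-cN+o(N)}$, then
$$c\,\limsup\mathbb Q_N(E_N)\le\nu(\Sigma).$$

*Proof.* Divide the clocks into cells, each consisting of one site and a time interval of length at most $1/N$. Order the cells. The chain rule writes the entropy as the sum, over the cells, of the conditional relative entropy of a cell given all earlier ones. Put $1/N$ times each term at the location of its cell, and let $\nu$ be a weak limit of these measures.

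Since $\mathbb P$ is a product, convexity shows that conditioning on fewer cells decreases each term. So the entropy of the marginal on any set of cells is at most the sum of their terms. Apply (4.5) to the marginal on the cells that meet $\Sigma$. ∎

### 5.4 The upper bound

By (A3), it suffices to prove the local bound at a path $h\in\mathcal X$. Suppose
$$\lim_{\theta\to0}\limsup_N\tfrac1N\log\mathbb P(\|h^N-h\|_\infty\le\theta)=-I>-\infty .$$
Along a subsequence, condition on these events with $\theta=\theta_N\to0$ slowly. This gives laws $\mathbb Q_N$ as in Lemma 5.2, and a measure $\nu$ of mass at most $I$.

Suppose $X_v(z,\tau)>\delta$. Compare $h^N$ with a plane of slope $v$ that lies above it, or below it, on the base of $Q(z,\tau)$. By (A1), for large $N$ the following holds $\mathbb Q_N$-almost surely: either the box contains a long chain, or the event of Lemma 5.1(1) occurs. Hence
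$$\nu(Q(z,\tau))\ge\tau\min(1,\delta^2/K).$$
So $h$ is tame, and it is regular by Lemma 2.2(3).

At a jump $z$ with $u^->u^+$, we have $h\le W_z+o(\tau)$ on the base, and $h(z)=W_z(z)$. The same argument with Lemma 5.1(2) gives $\nu(Q(z,\tau))\ge\tau(\mathcal C(W_z)-o(1))$. By (4.6) and (2.1),
$$I_{JV}(h)=H(h)\le J(h)\le I .$$

### 5.5 The lower bound

Let $I_{JV}(h)<\infty$. Apply Lemma 3.1 with $R=3K$ and intervals of length at most $\tau_0$. Consider one interval $[t_0,t_0+\tau]$, with wedges $W_i$ and error $e$. Restart $h^N$ from $h(t_0)$. We claim that, on this interval,
$$\liminf\tfrac1N\log\mathbb P\Big(\|h^N-h\|_\infty\le13\delta\tau+\int e\Big)\ge-\tau\sum_i\mathcal C(W_i). \tag{5.2}$$

For each $i$, let $w_i^N$ and $E_i$ be the process and the event of Lemma 5.1(3), with $\theta=\theta_N\to0$ slowly. These events use disjoint sets of clocks. Put $\mathbb Q_N=\mathbb P(\,\cdot\mid\bigcap_iE_i)$. From any subsequence, Lemma 5.2 extracts a measure $\nu$ of mass at most $\tau\sum_i\mathcal C(W_i)$.

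*The measure $\nu$ is carried by the axes.* Let $z_1,\dots,z_n$ be the points of the $i$-th axis at times $t_0+\tau/n,\dots,t_0+\tau$, with $n$ large. Under $\mathbb Q_N$, the process $w_i^N$ follows $W_i$ within $\theta_N$. So in each box $Q(z_l,\tau/n)$, either there is a long chain or the event of Lemma 5.1(2) occurs, with arbitrarily small tolerance.

These $n$ events are independent under $\mathbb P$. By Lemma 5.2, the union of the boxes has $\nu$-mass at least $\tau\mathcal C(W_i)$. Letting $n\to\infty$, the axis itself has at least this mass. This exhausts the total mass of $\nu$.

*Limits of $h^N$ are modelled by the same wedges.* By (A3), along a further subsequence $h^N$ converges in law under $\mathbb Q_N$ to a random path $\hat h$, with $\hat h(t_0)=h(t_0)$.

Fix $v$ and a box that misses the axes. This box has $\nu$-measure zero. By Lemma 5.2, a long chain in it and the event of Lemma 5.1(1) both have $\mathbb Q_N$-probability tending to zero. So $X_v=0$ for $\hat h$ on this box, almost surely. By continuity this holds simultaneously for all such boxes and all $v$. Thus $\hat h$ has no bad point off the axes.

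By independence, a long chain among the clocks used by $E_i$ has $\mathbb Q_N$-probability at most $e^{-2N\tau}/\mathbb P(E_i)$, which tends to zero. Comparison with $w_i^N$ therefore gives $|\hat h-W_i|\le\delta\tau/4$ within distance $2\tau$ of the $i$-th axis. So the wedges $W_i$ model $\hat h$, with $R=2$ and error $0$.

*Conclusion.* The control in Lemma 3.2 is determined by $\delta$ and the wedges. Hence one and the same solution of (1.3), started from $h(t_0)$, tracks both $h$ and $\hat h$. This gives
$$\|\hat h-h\|_\infty\le12\delta\tau+\int e .$$
So the event in (5.2) has $\mathbb Q_N$-probability tending to one. Its $\mathbb P$-probability is eventually at least $\frac12\prod_i\mathbb P(E_i)$, which proves (5.2).

The events (5.2) for different time intervals are independent, and by (A1) their errors add. Therefore the process started from $h_0$ satisfies
$$\liminf\tfrac1N\log\mathbb P(\|h^N-h\|_\infty\le C_h\delta)\ge-J(h)-\delta\ge-I_{JV}(h)-\delta .$$
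Letting $\delta\to0$ completes the proof of Theorem 3. ∎

**Remark.** The stationary wedge with $u^\mp=(1\pm\sqrt y)/2$ carries the current $(1-y)/4$. Its cost is $\sqrt y-(1-y)\operatorname{artanh}\sqrt y$. This agrees with the one-point rate that Das and Zhu [DZ] derived from exact formulas.

## References

- [AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.
- [AMT] F. Ancona, E. Marconi, L. Talamini, On the structure of entropy dissipation and regularity for quasi-entropy solutions to 1d scalar conservation laws and to isentropic Euler system with γ = 3, arXiv:2601.03739.
- [BBMN] G. Bellettini, L. Bertini, M. Mariani, M. Novaga, Γ-entropy cost for scalar conservation laws, *Arch. Ration. Mech. Anal.* 195 (2010); arXiv:0712.1198.
- [DeZ] A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
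- [DG] K. Dareiotis, B. Gess, Nonlinear diffusion equations with nonlinear gradient noise, *Electron. J. Probab.* 25 (2020); arXiv:1811.08356.
- [DOW1] C. De Lellis, F. Otto, M. Westdickenberg, Structure of entropy solutions for multi-dimensional scalar conservation laws, *Arch. Ration. Mech. Anal.* 170 (2003).
- [DOW2] C. De Lellis, F. Otto, M. Westdickenberg, Minimal entropy conditions for Burgers equation, *Quart. Appl. Math.* 62 (2004).
- [DZ] S. Das, W. Zhu, Upper-tail large deviation principle for the ASEP, *Electron. J. Probab.* 27 (2022).
- [FG] B. Fehrman, B. Gess, Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift, *Invent. Math.* 234 (2023); arXiv:1910.11860.
- [GP] F. Golse, B. Perthame, Optimal regularizing effect for scalar conservation laws, *Rev. Mat. Iberoam.* 29 (2013).
- [J] L. Jensen, *Large deviations of the asymmetric simple exclusion process in one dimension*, Ph.D. thesis, New York University, 2000.
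- [KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.
- [M] M. Mariani, Large deviations principles for stochastic scalar conservation laws, *Probab. Theory Related Fields* 147 (2010); arXiv:0804.0997.
- [Ma] E. Marconi, The rectifiability of the entropy defect measure for Burgers equation, arXiv:2004.09932.
- [QT] J. Quastel, L.-C. Tsai, Hydrodynamic large deviations of TASEP, arXiv:2104.04444.
- [R] F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$, *Comm. Math. Phys.* 140 (1991).
- [V] S. R. S. Varadhan, Large deviations for the asymmetric simple exclusion process, *Adv. Stud. Pure Math.* 39 (2004).
- [Vi] Y. Vilensky, *Large deviation bounds for the totally asymmetric simple exclusion process*, Ph.D. thesis, New York University, 2008.
- [Z] R. Zhang, Large deviations for stochastic porous media equations, arXiv:2003.14213.
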